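# Solving Online Portfolio Selection in Nearly Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** In online portfolio selection, an investor picks a distribution $x_t$ over $d$ assets in each of $T$ rounds and then sees the returns $a_t\in\mathbb R^d_{\ge0}$. The goal is to keep the regret
$$\max_{u}\ \sum_{t=1}^T\log\langle a_t,u\rangle-\sum_{t=1}^T\log\langle a_t,x_t\rangle$$
small, where $u$ ranges over all fixed distributions. Cover's universal portfolio has the optimal regret $O(d\log T)$, but is expensive to compute.

We give an algorithm with expected regret $O(d\log T)$ on every sequence of returns, whose total running time is
$$O(dT\log T+d^3\log^4T).$$
For $T\ge d^2$ this is the size of the input, up to logarithmic factors. The best previous time known to us for this regret is $\widetilde O(d^2T^2)$ [Jézéquel, Ostrovskii, Gaillard'22]. A deterministic variant has the same regret and takes $\widetilde O(d^2T)$ time.

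The algorithm carries two ideas of [Lee, Song, Zhang'19] from interior point methods over to online learning:

- We follow the regularized leader only within an $\ell_\infty$ neighborhood, using a step for which recentering *lowers* the regret.
- We play a sketched iterate and rarely compute the exact one. Only $\widetilde O(d)$ linear systems are solved, however large $T$ is.

## 1 Introduction

Online portfolio selection, introduced by Cover [Cov91], is one of the basic problems of online learning. It is also the problem of predicting under logarithmic loss as well as the best mixture of $d$ experts [OLL17]. Its losses have unbounded gradients, so the standard guarantees of online convex optimization do not apply.

Let $\Delta$ be the probability simplex in $\mathbb R^d$. In round $t$ the algorithm plays $x_t\in\Delta$, receives a nonzero $a_t\in\mathbb R^d_{\ge0}$, and pays $\ell_t(x_t)$, where
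$$\ell_t(u)=-\log\langle a_t,u\rangle,\qquad \mathrm{Regret}=\sum_{t=1}^T\ell_t(x_t)-\min_{u\in\Delta}\sum_{t=1}^T\ell_t(u).$$
The minimax regret is asymptotic to $\frac{d-1}{2}\log T$ [OC98]. Randomization cannot lower it, because averaging the portfolios over the random choices only decreases the loss. How quickly regret of this order can be attained is a long-standing question; see the open problem of van Erven, van der Hoeven, Kotłowski and Koolen [EHKK20]. We show that, for long horizons, it takes little more time than reading the returns.

**Theorem 1.1** (Main result, informal version of Theorem C.5). *Let $T\ge d\ge2$.*

1. *There is a randomized algorithm with expected regret $O(d\log T)$ on every sequence of returns, and total running time $O(dT\log T+d^3\log^4T)$.*
2. *There is a deterministic algorithm with regret $O(d\log T)$ on every sequence of returns, and total running time $O(d^2T\log^2T)$.*

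**Remark 1.2.** Neither part assumes any bound on the returns or the gradients. In Part 1 the sequence is arbitrary, but does not depend on the algorithm's random choices. Part 2 also covers a market that reacts to the investor. Both time bounds are totals, and a single round can cost more than the average.

### 1.1 Related Work

The table lists the best trade-offs known to us. Logarithmic factors are omitted from the times, and $B$ is an assumed bound on the gradients.

| Algorithm | Regret | Average time per round |
|---|---|---|
| Universal portfolio [Cov91, KV02] | $d\log T$ | $\mathrm{poly}(d,T)$ |
| Online Newton step [HAK07] | $Bd\log T$ | $\mathrm{poly}(d)$ |
| Soft-Bayes [OLL17] | $\sqrt{dT\log d}$ | $d$ |
| Ada-BARRONS [LWZ18] | $d^2\log^4T$ | $d^{2.5}T$ |
| Damped online Newton step [MR22] | $d^2\,\mathrm{polylog}\,T$ | $d^3$ |
| BISONS [ZAK22] | $d^2\log^2T$ | $\mathrm{poly}(d)$ |
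| VB-FTRL [JOG22] | $d\log T$ | $d^2T$ |
| Theorem 1.1, deterministic | $d\log T$ | $d^2$ |
| Theorem 1.1, randomized | $d\log T$ | $d+d^3/T$ |

The candidate proposed in [EHKK20] was to follow the leader with a logarithmic barrier. Zimmert, Agarwal and Kale [ZAK22] showed that its regret can be exponential in $d$. The closest result to ours is that of Jézéquel, Ostrovskii and Gaillard [JOG22], who repair this method with a volumetric barrier. Their algorithm revisits every past loss in every round. We borrow from [LWZ18, ZAK22] the idea of creating negative regret and spending it on restarts.

Our starting point is the work of Lee, Song and Zhang [LSZ19] on empirical risk minimization, which builds on [CLS19]. They observe that an iterative method that tolerates $\ell_\infty$ errors can run on an explicit sketched iterate, while the exact iterate is kept implicitly and used for occasional corrections. They do not consider online problems.

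Lazy updates of a Hessian go back to Karmarkar [Kar84]. Estimating leverage scores by random projection is due to Spielman and Srivastava [SS11], and sampling rows online by their scores is due to Cohen, Musco and Pachocki [CMP16]. Jiang, Peng and Weinstein [JPW23] combine the two for dynamic least squares. Sketched versions of the online Newton step appear in [LACL16, CLV17]. These need bounded gradients, and their savings depend on the spectrum of the data or come at a cost in regret.

## 2 Overview of Techniques

An offline method only needs its last iterate to be good. An online method pays for every iterate, and here it can afford an average excess of only about $d/T$ per round. Our main observation is that the errors of a robust, sketched method can be given a favorable sign. We arrange for the expensive operations to be accompanied by negative regret, and use this to bound both the regret and the number of such operations.

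Section 4 and Appendix A develop the robust path. Appendix B gives the data structure, and Appendix C combines the two. Appendices D and E contain routine facts.

### 2.1 Central Path Method

The points
$$\arg\min_{x\in\Delta}\ \sum_{s\le t}\ell_s(x)-\lambda\sum_{j=1}^d\log x_j$$
form a central path indexed by the round $t$. Playing them gives regret about $\lambda d\log T+\sum_t\tau_t$, where $\tau_t$ is the leverage score of the new gradient with respect to the Hessian.

Each new loss raises the log-determinant of the Hessian by about $\tau_t$. If nothing else changed, this would give $\sum_t\tau_t=O(d\log T)$. However, the Hessians of old losses can shrink when $x$ moves, so the determinant can also fall.

### 2.2 Robust Central Path

Each logarithmic term has an argument $z_i$ and a dual variable $y_i$. On the central path $y_iz_i=1$. We only require $y_iz_i$ to be within a small constant of $1$.

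When $z_i$ moves, we change $y_i$ by three quarters of the amount that Newton's method prescribes. A sustained movement of $z_i$ therefore pushes $y_iz_i$ to the edge of the allowed interval. Pushing it back is a dual ascent step, and it improves our lower bound on the loss of the best portfolio. A term must move by a constant factor before we update its Hessian, and the gains collected by then pay for the fall in the determinant.

### 2.3 Speeding up via Sketching

We group the rounds into windows. In a window we keep the exact point $x$ fixed and accumulate the sum $G$ of the new gradients. If $M$ is the inverse Hessian, the pair $(x,G)$ implicitly represents the Newton iterate $x-MG$. We play
$$x-K\,ZZ^\top G,$$
where $K$ is a large constant and $Z$ has $O(\log T)$ Gaussian columns with $\mathbb E[ZZ^\top]=M$. This takes $O(d\log T)$ time.

The played point may be far from the Newton iterate in the Hessian norm, but each coordinate has small relative error. Since we overshoot by the factor $K$, the loss in the window contains the negative term $-\frac K2\|Z^\top G\|_2^2$. This is more than the cost of the exact step at the end of the window.

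### 2.4 Maintaining the Sketch

We keep the gradient of every loss. We keep its curvature only with probability about $\tau_t$, which the sketch estimates. A window ends when a loss is sampled or when $\|Z^\top G\|_2^2$ reaches a constant fraction of $\lambda$.

After sufficiently many windows or Hessian updates, on the order of $d\log T$, the negative terms add up to a large multiple of $\lambda d\log T$. They then pay for a restart with $\lambda$ doubled. There are $O(\log T)$ restarts, so all the linear algebra takes $\widetilde O(d^3)$ time.

## 3 Preliminaries

We assume that $T\ge d\ge2$ and that $T$ is known. Real arithmetic, square roots, logarithms, and uniform or Gaussian samples have unit cost. The notation $\widetilde O$ hides powers of $\log T$. The constants in $O(\cdot)$ and $\lesssim$ are absolute.

For $H\succeq0$, let $\|u\|_H^2=u^\top Hu$. For weights $w_i\ge1$, let
$$\|h\|_w^2=\sum_iw_ih_i^2,\qquad\|h\|_{w,1}=\sum_iw_i|h_i|.$$
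Then $\|h\|_\infty\le\|h\|_w\le\|h\|_{w,1}$.

Let $\mathcal T=\{p:\langle\mathbf 1,p\rangle=0\}$, and let the columns of $Q$ be an orthonormal basis of $\mathcal T$. We write $g\equiv g'$ if $g-g'$ is a multiple of $\mathbf 1$. For $H\succ0$, the inverse and the determinant on $\mathcal T$ are
$$H^\dagger=Q(Q^\top HQ)^{-1}Q^\top,\qquad \mathrm{Det}\,H=\det(Q^\top HQ).$$
The vector $H^\dagger g$ is the unique $p\in\mathcal T$ with $Hp\equiv g$. Also $H^\dagger HH^\dagger=H^\dagger$, and $\|g\|_{H^\dagger}$ is the maximum of $\langle g,p\rangle$ over $p\in\mathcal T$ with $\|p\|_H\le1$. If $H'=H+\kappa vv^\top\succ0$, then
$$H'^\dagger=H^\dagger-\frac{\kappa H^\dagger vv^\top H^\dagger}{1+\kappa\|v\|_{H^\dagger}^2},\qquad \mathrm{Det}\,H'=(1+\kappa\|v\|_{H^\dagger}^2)\,\mathrm{Det}\,H.\tag{1}$$

For $r>0$, let $D(r)=r-1-\log r\ge0$. The inequality $D(yr)\ge0$ gives
$$D(r)\ge(1-y)r+\log y\qquad\text{for all }y>0.\tag{2}$$
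If $x,u\in\Delta$ are positive and $v=a_t/\langle a_t,x\rangle$, then
$$\ell_t(u)=\ell_t(x)-\langle v,u-x\rangle+D(\langle v,u\rangle).\tag{3}$$

## 4 Robust Central Path

By (3), each loss is an affine function plus a curvature term. This section gives a deterministic method that receives affine functions and curvature terms separately.

### 4.1 Newton Step

**Definition 4.1.** Fix $\lambda\ge1$. A *state* consists of a positive point $x\in\Delta$, an affine function $F$, and a list of *terms*. Term $i$ has a nonzero vector $v_i\ge0$, a weight $w_i\ge1$, a dual variable $y_i>0$, and a stored value $\bar z_i>0$. The first $d$ terms are the *barrier terms*, with $v_j=d\,e_j$ and $w_j=\lambda$. We put
$$z_i=\langle v_i,x\rangle,\qquad\mu_i=y_iz_i-1,\qquad W=\sum_iw_i,$$
$$H=\sum_i\frac{w_iv_iv_i^\top}{z_i^2},\qquad\bar H=\sum_i\frac{w_iv_iv_i^\top}{\bar z_i^2}.$$

Let $X=\mathrm{diag}(x)$. The barrier terms contribute $\lambda X^{-2}$ to $H$. For nonzero $v\ge0$, the ratio $\langle v,p\rangle/\langle v,x\rangle$ is an average of the numbers $p_j/x_j$. Therefore
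$$\frac{|\langle v,p\rangle|}{\langle v,x\rangle}\le\|p\|_{X^{-2}}\le\frac{\|p\|_H}{\sqrt\lambda},\qquad\text{and}\qquad H\preceq WX^{-2}.\tag{4}$$

By (2), the dual variables define an affine lower bound on the objective:
$$L(u):=F(u)+\sum_iw_i\big((1-y_i)\langle v_i,u\rangle+\log y_i\big)\ \le\ F(u)+\sum_iw_iD(\langle v_i,u\rangle).\tag{5}$$
We will keep $L$ constant on $\Delta$, which is dual feasibility.

Suppose that the gradient of $F$ changes by $G$, and that we want to correct $\mu$ by $\tilde h$. We move $x$ to $x+p$ and $y_i$ to $y_i+\eta_i/z_i$, where
$$\xi_i=\frac{\langle v_i,p\rangle}{z_i},\qquad\eta_i=\tilde h_i-\tfrac34\xi_i.\tag{6}$$
The gradient of $L$ changes by $G-\sum_iw_i\eta_iv_i/z_i$. So $L$ stays constant on $\Delta$ if $p\in\mathcal T$ satisfies
$$\tfrac34Hp\equiv-G+\sum_i\frac{w_i\tilde h_iv_i}{z_i}.\tag{7}$$

### 4.2 Robust Central Path Method

Let $\delta=1/200$. Let $\epsilon\le\delta/10$ be a small absolute constant, fixed in Lemma A.2. The *centering direction* $h$ of a state moves each $\mu_i$ to the nearest point of $[-\delta,\delta]$:
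$$h_i=-\mathrm{sign}(\mu_i)\max(|\mu_i|-\delta,0).$$
The method has three operations.

- **Initialize**$(\lambda)$. Set $x=\mathbf 1/d$ and $F=0$. Create the barrier terms with $y_j=\bar z_j=1$.
- **Insert**$(v,w)$, where $v\ge0$, $\langle v,x\rangle=1$ and $w\ge1$. Add this term with $y=\bar z=1$.
- **Step**$(f)$, where $f$ is affine and its gradient $G$ satisfies $\gamma:=\|G\|_{H^\dagger}\le\epsilon\sqrt\lambda$.
  - Find $p\in\mathcal T$ and $r$ with $\|r\|_{w,1}\le\epsilon/(10T)$ such that (7) holds for $\tilde h=h+r$.
  - Set $y_i\leftarrow y_i+\eta_i/z_i$ for all $i$. Then set $x\leftarrow x+p$ and $F\leftarrow F+f$.
  - For each $i$ that now has $|\log(z_i/\bar z_i)|>1/4$, set $\bar z_i\leftarrow z_i$. We call this a *reset* of weight $w_i$.

The vector $r$ leaves room for an inexact linear solver.

**Theorem 4.2** (Robust central path). *There is an absolute constant $C_1\ge1$ with the following property. Run Initialize$(\lambda)$, followed by any sequence of Insert operations and at most $T$ Step operations. Let $f^{(k)},\gamma^{(k)},x^{(k)},h^{(k)}$ be the values at the start of the $k$-th Step. Let $R$ be the total weight of all resets, and let $J$ be the total increase of $\log\mathrm{Det}\,\bar H$ caused by Insert. Then:*

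1. *For every positive $u\in\Delta$,*
$$\sum_k\big(f^{(k)}(x^{(k)})-f^{(k)}(u)\big)\le\sum_iw_iD(\langle v_i,u\rangle)+C_1\Big(1+\sum_k(\gamma^{(k)})^2\Big)-\delta\sum_k\|h^{(k)}\|_{w,1}.$$
2. $R\le C_1\big(1+\sum_k(\gamma^{(k)})^2+\sum_k\|h^{(k)}\|_{w,1}\big)$.
3. *At all times $\frac12H\preceq\bar H\preceq2H$. Moreover, $J\le d\log(4W/\lambda)+3R/\lambda$.*

*Proof.* Appendix A defines a potential $\Phi\le L$. It starts at $0$ and is not changed by Insert. By Lemma A.2, the $k$-th Step increases it by at least
$$f^{(k)}(x^{(k)})+\delta\|h^{(k)}\|_{w,1}-O\big((\gamma^{(k)})^2+1/T\big).$$
Summing over $k$ and applying (5) with $F=\sum_kf^{(k)}$ gives Part 1. Part 2 is Lemma A.3, and Part 3 is Lemma A.4. ∎

# Appendix

## A Robust Central Path

This section proves the lemmas used in Theorem 4.2.

### A.1 Outline of Analysis

| Statement | Quantity controlled |
|---|---|
| Lemma A.1 | the step $\xi$ and the centering direction $h$ |
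| Lemma A.2 | the potential $\Phi$ |
| Lemma A.3 | the weight $R$ of the resets |
| Lemma A.4 | the determinant of $\bar H$ |

A prime marks a value after a Step. The implied constants in this section do not depend on the choice of $\epsilon\le\delta/10$.

We write $L$ also for the constant value of $L$ on $\Delta$, and define
$$\Phi=L-\sum_iw_i\,\psi(\mu_i),\qquad\psi(\mu)=\log(1+\mu)-\tfrac14\log(1+4\mu).$$
Since $(1+\mu)^4\ge1+4\mu$, we have $\psi\ge0$ and $\Phi\le L$. A new term has $y_i=1$ and $\mu_i=0$, so it contributes nothing to $L$, $\Phi$ or $h$. The function $\psi$ is chosen so that the terms linear in $\xi$ cancel in Lemma A.2.

### A.2 Changes in $x$ and $\mu$

**Lemma A.1.** *After every operation, $x$ and $y$ are positive, $L$ is constant on $\Delta$, and*
$$\|h\|_w\le2\epsilon\sqrt\lambda,\qquad\|h\|_\infty\le2\epsilon.$$
*In particular $\|\mu\|_\infty\le2\delta$. In every Step, $\|\xi\|_\infty\le4.2\epsilon$ and*
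$$\|\tilde h\|_w^2+\|\xi\|_w^2\lesssim\gamma^2+\epsilon\|h\|_{w,1}+1/T.\tag{8}$$

*Proof.* The invariants hold after Initialize, and Insert preserves them. Consider a Step. We have $\|\xi\|_w=\|p\|_H$. Taking the inner product of (7) with $p\in\mathcal T$ gives
$$\tfrac34\|\xi\|_w^2=-\langle G,p\rangle+\sum_iw_i\tilde h_i\xi_i\le(\gamma+\|\tilde h\|_w)\|\xi\|_w.$$
Hence
$$\|\xi\|_w\le\tfrac43(\gamma+\|\tilde h\|_w)\le\tfrac43\cdot3.1\,\epsilon\sqrt\lambda\le4.2\,\epsilon\sqrt\lambda.$$
The first of these inequalities proves (8), because $\|h\|_w^2\le2\epsilon\|h\|_{w,1}$ and $\|r\|_w\le1/T$.

By (4), $\|\xi\|_\infty\le4.2\epsilon$. For the barrier terms $\xi_j=p_j/x_j$, so $x'>0$. By (6), $\|\eta\|_\infty\le6\epsilon$, so $y_i'z_i=1+\mu_i+\eta_i>0$. Equation (7) keeps $L$ constant on $\Delta$.

Finally, $1+\mu_i'=(1+\mu_i+\eta_i)(1+\xi_i)$. With (6) this gives
$$\mu_i'=\mu_i+h_i+r_i+\big(\tfrac14+\mu_i+\eta_i\big)\xi_i.\tag{9}$$
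Here $|\mu_i+h_i|\le\delta$ and $|\frac14+\mu_i+\eta_i|\le\frac13$. So $|h_i'|\le|r_i|+|\xi_i|/3$, which gives $\|h'\|_w\le1.5\epsilon\sqrt\lambda$ and $\|h'\|_\infty\le1.5\epsilon$. ∎

### A.3 Potential Maintenance

**Lemma A.2.** *If $\epsilon$ is a small enough absolute constant, every Step satisfies*
$$\Phi'\ge\Phi+f(x)+\delta\|h\|_{w,1}-O(\gamma^2+1/T).$$

*Proof.* Both $L$ and $L'$ are constant on $\Delta$, so we may evaluate both at the old point $x$. Since $y_i'/y_i=1+\eta_i/(1+\mu_i)$,
$$\Phi'-\Phi=f(x)+\sum_iw_i\Big[\log\Big(1+\frac{\eta_i}{1+\mu_i}\Big)-\eta_i-\psi(\mu_i')+\psi(\mu_i)\Big].$$
Fix $i$ and drop the index. The derivative of $\psi$ is $\frac{3\mu}{(1+\mu)(1+4\mu)}$, and its second derivative is bounded on $[-2\delta,2\delta]$. By (9),
$$\mu'-\mu=\tilde h+\tfrac14(1+4\mu)\xi+O(\tilde h^2+\xi^2).\tag{10}$$
By Taylor's theorem, the bracket equals the following, up to an error $O(\tilde h^2+\xi^2)$:
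$$-\frac{\mu}{1+\mu}\Big(\tilde h-\frac34\xi\Big)-\frac{3\mu}{(1+\mu)(1+4\mu)}\Big(\tilde h+\frac{1+4\mu}4\xi\Big)=-\frac{4\mu}{1+4\mu}\,\tilde h.$$

If $h\ne0$, then $h$ and $\mu$ have opposite signs and $\delta<|\mu|\le2\delta$. So in all cases the last expression is at least $3\delta|h|-|r|$. Summing over the terms and using (8), we get
$$\Phi'-\Phi\ge f(x)+(3\delta-O(\epsilon))\|h\|_{w,1}-O(\gamma^2+1/T).$$
We fix $\epsilon$ so that the $O(\epsilon)$ term is at most $2\delta$. ∎

### A.4 Movement of $\bar z$

**Lemma A.3.** $R\lesssim1+\sum_k\big((\gamma^{(k)})^2+\|h^{(k)}\|_{w,1}\big)$.

*Proof.* Let $\chi_i=\log z_i-\log(1+4\mu_i)$. In one Step, $\log z_i$ changes by $\xi_i+O(\xi_i^2)$. By (10), $\log(1+4\mu_i)$ changes by $\xi_i+O(|\tilde h_i|+\xi_i^2)$. Hence, by (8),
$$\sum_iw_i|\chi_i'-\chi_i|\lesssim\|\tilde h\|_{w,1}+\|\xi\|_w^2\lesssim\gamma^2+\|h\|_{w,1}+1/T.$$

When term $i$ is reset, $\log z_i$ has changed by more than $1/4$ since the term was created or last reset. Over the same period, $\log(1+4\mu_i)$ has changed by at most $\log(1.04/0.96)<0.1$. So $\chi_i$ has changed by at least $0.15$. For each $i$ these periods are disjoint. Summing the displayed bound over the at most $T$ Steps proves the lemma. ∎

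### A.5 Changes in the Determinant

**Lemma A.4.** *At all times $\frac12H\preceq\bar H\preceq2H$, and $J\le d\log(4W/\lambda)+3R/\lambda$.*

*Proof.* We have $|\log(z_i/\bar z_i)|\le1/4$ before a Step, and therefore $|\log(z_i/\bar z_i)|\le1/3$ throughout it. Since $e^{2/3}<2$, each term of $\bar H$ is always within a factor $2$ of the matching term of $H$.

A reset of term $i$ changes $\bar H$ by $\kappa w_iv_iv_i^\top/z_i^2$ with $|\kappa|\le1$. By (4), $\|v_i/z_i\|_{\bar H^\dagger}^2\le2/\lambda$ both before and after the reset. Applying (1) to the smaller of the two matrices shows that $\log\mathrm{Det}\,\bar H$ changes by at most $2w_i/\lambda$. So $J$ is at most $2R/\lambda$ plus the net increase of $\log\mathrm{Det}\,\bar H$.

Let $\bar H_0$ be the part of $\bar H$ that comes from the barrier terms. Initially $\bar H=\bar H_0$. At the end, (4) gives
$$\bar H\preceq2WX^{-2}\preceq(4W/\lambda)\bar H_0.$$
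There are at most $R/\lambda$ resets of barrier terms. Each at most doubles one rank-one summand of $\bar H_0$, so by (1) it at most doubles $\mathrm{Det}\,\bar H_0$. The net increase of $\log\mathrm{Det}\,\bar H$ is therefore at most $d\log(4W/\lambda)+R/\lambda$. ∎

## B Central Path Maintenance

This section implements the three operations and adds a fourth, which draws a sketch. We store $x$, the terms, and the matrix $M=\bar H^\dagger$. The function $F$ is needed only in the analysis.

**Theorem B.1** (Central path maintenance). *Assume $\lambda\le T$ and $W\le2\lambda T^2$. Let $N\ge d$ be the current number of terms. The following can be supported in $O(Nd)$ space, in addition to the output.*

1. *Initialize and Insert take $O(d^2)$ time.*
2. *Step takes $O(Nd\log T)$ time, plus $O(d^2)$ for each reset.*
3. *Sketch$(b)$ takes $O(Ndb)$ time. It returns $Z\in\mathbb R^{d\times b}$ with independent $\mathcal N(0,M/b)$ columns.*

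### B.1 Proof of Theorem B.1

Initially $M=(I-\mathbf 1\mathbf 1^\top/d)/(\lambda d^2)$. Each insertion or reset is a rank-one change of $\bar H$, and (1) updates $M$ in $O(d^2)$ time. Lemma B.2 finds $p$ and $r$, and the rest of a Step takes $O(Nd)$ time.

For each column of $Z$, draw independent standard Gaussians $\zeta_i$ and compute
$$b^{-1/2}M\sum_i\sqrt{w_i}\,\zeta_iv_i/\bar z_i.$$
Its covariance is $M\bar HM/b=M/b$. ∎

### B.2 Solving the Newton System

**Lemma B.2.** *The vectors $p$ and $r$ required by Step can be found in $O(Nd\log T)$ time.*

*Proof.* Let $c=-G+\sum_iw_ih_iv_i/z_i$ and $p^*=\frac43H^\dagger c$. As in Lemma A.1, $\|p^*\|_H\le4\epsilon\sqrt\lambda$. Start from $p=0$ and repeat
$$p\leftarrow p+\tfrac12M\big(\tfrac43c-Hp\big).$$
One iteration takes $O(Nd)$ time, since $Hp$ can be computed term by term. It multiplies $p-p^*$ by $I-\frac12MH$. On $\mathcal T$, the map $MH$ is self-adjoint for the inner product given by $H$, and its eigenvalues lie in $[\frac12,2]$. So each iteration multiplies $\|p-p^*\|_H$ by at most $3/4$. After $O(\log T)$ iterations, $\|p-p^*\|_H\le\epsilon/(20T^3)$.

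Let $s=\frac34Hp-c$. Set $r_j=x_j(s_j-\langle x,s\rangle)/\lambda$ for the barrier terms, and $r_i=0$ for the others. Then
$$\sum_iw_ir_iv_i/z_i=s-\langle x,s\rangle\mathbf 1\equiv s,$$
so (7) holds exactly.

Adding a multiple of $\mathbf 1$ to $s$ does not change $r$. To bound $r$, we may therefore take $s=\frac34H(p-p^*)$. Using $v_i\ge0$, $\langle v_i,x\rangle=z_i$ and $W\le T^4$, we get
$$\|r\|_{w,1}\le2\sum_jx_j|s_j|\le2\sum_iw_i\frac{|\langle v_i,p-p^*\rangle|}{z_i}\le2\sqrt W\,\|p-p^*\|_H\le\frac{\epsilon}{10T}.\qquad∎$$

## C Combining Robust Central Path with Data Structure

We now define the online algorithm and prove the main result. All the parameters below except $b$ are absolute constants.

| Notation | Value | Role |
|---|---|---|
| $K$ | $8C_1+1$ | overshoot |
| $\theta$ | $\delta/(72C_1)$ | cost of leverage |
| $\rho$ | $\min(\epsilon/4,\sqrt{\theta/2}/K)$ | radius of a window |
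| $\lambda_0$ | $\max(K/\theta,2/\rho)$ | first barrier weight |
| $\Gamma$ | $12/\delta$ | restart threshold |
| $b$ | $\lceil112\log T\rceil$ | sketch size |

**Algorithm Main.** Set $\lambda=\lambda_0$. While rounds remain and $\lambda<T/d$, run the following *epoch*.

1. Call Initialize$(\lambda)$ and set $A=0$.
2. While rounds remain and $A<\Gamma\lambda d\log T$, run the following *window*.
   - Let $Z=\text{Sketch}(b)$ and $\widehat M=ZZ^\top$, kept in factored form. Set $G=0$.
   - In each round $t$ of the window:
     - Play $x_t=x-K\widehat MG$ and receive $a_t$.
     - Set $v_t=a_t/\langle a_t,x\rangle$, $\tau_t=\|v_t\|_{\widehat M}^2$ and $G\leftarrow G-v_t$.
     - If $\tau_t\ge1/(\lambda T)$, set $\omega_t=1/\tau_t$ with probability $\tau_t$. In all other cases set $\omega_t=0$.
     - End the window if $\|G\|_{\widehat M}^2\ge\rho^2\lambda$, if the sum of $\omega_s\tau_s$ over the window is at least $1$, or if $t=T$.
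   - Call Insert$(v_t,\omega_t)$ for each round of the window with $\omega_t>0$.
   - Call Step$(f)$, where $f(u)=\sum_t\big(\ell_t(x)-\langle v_t,u-x\rangle\big)$ is summed over the window. Its gradient is $G$.
   - Add $\|G\|_{\widehat M}^2+\|h\|_{w,1}$ to $A$, where $h$ is the centering direction used by this Step.
3. Double $\lambda$.

In any remaining rounds, play $x_t=\mathbf 1/d$.

The *deterministic variant* uses $\widehat M=M$ and $\omega_t=1$ throughout. Appendix D adds two safeguards for the unlikely event that a sketch fails.

### C.1 Guarantee for One Window

**Definition C.1.** Consider a window that starts in round $t_0$ with point $x$ and matrix $M$. It is *good* if
$$\tfrac12\|g\|_M^2\le\|g\|_{\widehat M}^2\le2\|g\|_M^2$$
holds for each of the following at most $3T$ vectors $g$:
$$e_j\quad(j\le d),\qquad\frac{a_t}{\langle a_t,x\rangle}\quad\text{and}\quad\sum_{s=t_0}^t\frac{a_s}{\langle a_s,x\rangle}\quad(t_0\le t\le T).$$

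These vectors do not depend on the window's sketch, because gradients are taken at $x$ and not at the played points. In the deterministic variant every window is good.

**Lemma C.2.** *Suppose that a window and all earlier windows are good. Then the following hold, with sums taken over the window.*

1. *Each $x_t$ lies in $\Delta$, and $\tau_t\le4/\lambda\le1$.*
2. *The calls to Insert and Step meet their requirements, and $\gamma\le2\|G\|_{\widehat M}$.*
3. *The insertions raise $\log\mathrm{Det}\,\bar H$ by at least $\frac13\sum_t\omega_t\tau_t$.*
4. $\sum_t\ell_t(x_t)\le f(x)-\frac K2\|G\|_{\widehat M}^2+\theta\lambda\sum_t\tau_t$.

*Proof.* Let $G_t$ be the value of $G$ after round $t$, with $G_{t_0-1}=0$. In every round of the window, $\|G_{t-1}\|_{\widehat M}<\rho\sqrt\lambda$.

**Part 1.** By (4) and $M\preceq2H^\dagger$, both $\|v_t\|_M^2$ and $\|e_j/x_j\|_M^2$ are at most $2/\lambda$. Since the window is good, their values under $\widehat M$ are at most $4/\lambda$. By Cauchy–Schwarz,
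$$\frac{|(x_t-x)_j|}{x_j}\le K\,\|e_j/x_j\|_{\widehat M}\,\|G_{t-1}\|_{\widehat M}\le2K\rho\le\frac12.$$
The range of $\widehat M$ lies in $\mathcal T$, so $x_t\in\Delta$.

**Part 2.** We have $\langle v_t,x\rangle=1$, and every nonzero $\omega_t$ is at least $1$. At the end of the window,
$$\|G\|_{\widehat M}\le\rho\sqrt\lambda+2/\sqrt\lambda\le2\rho\sqrt\lambda.$$
Insertions only increase $H$. Hence $\gamma\le\sqrt2\,\|G\|_M\le2\|G\|_{\widehat M}\le\epsilon\sqrt\lambda$.

**Part 3.** Let $\sigma=\sum_t\omega_t\tau_t$. Each summand is at most $1$, so the stopping rule gives $\sigma\le2$. The insertions multiply $\mathrm{Det}\,\bar H$ by
$$\det\Big(I+\sum_t\omega_tM^{1/2}v_tv_t^\top M^{1/2}\Big)\ge1+\sum_t\omega_t\|v_t\|_M^2\ge1+\sigma/2\ge e^{\sigma/3}.$$

**Part 4.** Let $s_t=\langle v_t,x_t-x\rangle=-Kv_t^\top\widehat MG_{t-1}$. Then $s_t^2\le K^2\rho^2\lambda\tau_t\le1/4$, and so
$$\ell_t(x_t)-\ell_t(x)=-\log(1+s_t)\le-s_t+s_t^2.$$
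Expanding $\|G_{t-1}-v_t\|_{\widehat M}^2$ gives
$$-s_t=\tfrac K2\big(\tau_t+\|G_{t-1}\|_{\widehat M}^2-\|G_t\|_{\widehat M}^2\big).$$
Sum over the window, and use $f(x)=\sum_t\ell_t(x)$ and $K/2+K^2\rho^2\lambda\le\theta\lambda$. ∎

### C.2 Guarantee for One Epoch

Fix $u\in\Delta$ with all $u_j\ge1/(dT)$. For a round $t$ in an epoch with parameter $\lambda$, define
$$D_t=D(\langle v_t,u\rangle),\qquad Y_t=(\omega_t-1)(D_t-\theta\lambda\tau_t).$$
The variable $Y_t$ is the error caused by sampling.

**Lemma C.3.** *Consider any initial sequence of windows of an epoch, and suppose that all windows so far are good. Let $A$ and $R$ be the values at its end, and let the sums run over its rounds. Then $W\le2\lambda T^2$,*
$$R\le C_1(1+4A),\qquad\sum_t\omega_t\tau_t\le15\,d\log T+\frac{9C_1(1+4A)}\lambda,\tag{11}$$
*and*
$$\sum_t\big(\ell_t(x_t)-\ell_t(u)\big)\le3\lambda d\log T-\frac\delta2A+\sum_tY_t.\tag{12}$$

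*Proof.* Every $\omega_t$ is at most $\lambda T$, so $W\le2\lambda T^2$ and $4W/\lambda\le T^5$. The bound on $R$ follows from Part 2 of Theorem 4.2 and Part 2 of Lemma C.2. Part 3 of Lemma C.2 gives $\sum_t\omega_t\tau_t\le3J$, and Part 3 of Theorem 4.2 then proves (11).

We turn to (12). Index the windows by $k$, and let $g_k$ be the final value of $\|G\|_{\widehat M}^2$ in window $k$. The barrier terms satisfy
$$\sum_j\lambda D(du_j)=-\lambda\sum_j\log(du_j)\le\lambda d\log T.$$
By (3), $\sum_kf^{(k)}(u)=\sum_t(\ell_t(u)-D_t)$. So Part 1 of Theorem 4.2 gives
$$\sum_kf^{(k)}(x^{(k)})\le\sum_t\big(\ell_t(u)+(\omega_t-1)D_t\big)+\lambda d\log T+C_1+\sum_k\big(4C_1g_k-\delta\|h^{(k)}\|_{w,1}\big).$$
Combine this with Part 4 of Lemma C.2. Since $K/2-4C_1\ge\delta$, we obtain
$$\sum_t\big(\ell_t(x_t)-\ell_t(u)\big)\le\lambda d\log T+C_1-\delta A+\theta\lambda\sum_t\omega_t\tau_t+\sum_tY_t.$$
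By (11) and the choice of $\theta$,
$$\theta\lambda\sum_t\omega_t\tau_t\le\lambda d\log T+1+\frac\delta2A.$$
Finally, $C_1+1\le\lambda\le\lambda d\log T$. ∎

**Lemma C.4** (Running time). *Up to its first bad window, the randomized algorithm uses $O(dT\log T+d^3\log^4T)$ time and $O(d^2\log T)$ space. The deterministic variant uses $O(d^2T\log^2T)$ time.*

*Proof.* Fix an epoch and leave out its last window. Then $A<\Gamma\lambda d\log T$, so (11) gives
$$R=O(\lambda d\log T),\qquad\sum_t\omega_t\tau_t=O(d\log T).$$
Each of these windows adds at least $\rho^2\lambda$ to $A$, or at least $1$ to $\sum_t\omega_t\tau_t$. So the epoch has $O(d\log T)$ windows. The last window resets each term at most once. Theorem B.1 applies because $\lambda<T/d$ and $W\le2\lambda T^2$.

**Randomized algorithm.** A round takes $O(db)=O(d\log T)$ time. A sampled round has $\omega_t\tau_t=1$ and ends its window, so there are $N=O(d\log T)$ terms. Every weight is at least $\lambda/4$, so there are $O(d\log T)$ resets. By Theorem B.1, the data structure takes $O(d^3\log^3T)$ time per epoch. There are $O(\log T)$ epochs.

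**Deterministic variant.** A round takes $O(d^2)$ time. An epoch of $n$ rounds has at most $n+d$ terms and $O(\lambda d\log T+n)$ resets. Its total time is
$$O\big((n+d)d^2\log^2T+\lambda d^3\log T\big).$$
There are at most $T/d$ epochs, and their values of $\lambda$ sum to at most $2T/d$. Adding up the epochs proves the bound. ∎

### C.3 Main Result

**Theorem C.5** (Main result, formal version of Theorem 1.1). *Let $T\ge d\ge2$, and let $a_1,\dots,a_T\in\mathbb R^d_{\ge0}\setminus\{0\}$ be any fixed sequence. Algorithm Main, with the safeguards of Appendix D, satisfies*
$$\mathbb E[\mathrm{Regret}]\le3\lambda_0\,d\log T+6,$$
*where $\lambda_0$ is an absolute constant. It always uses $O(dT\log T+d^3\log^4T)$ time and $O(d^2\log T)$ space. The deterministic variant satisfies the same regret bound and uses $O(d^2T\log^2T)$ time.*

*Proof.* The time and space bounds follow from Lemma C.4 and the second safeguard.

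Let $u^*$ minimize $\sum_t\ell_t$ over $\Delta$, and let $u=(1-1/T)u^*+\mathbf 1/(dT)$. This point is not random. Call a round *live* if it comes before the first bad window. If there is no bad window, all rounds are live.

**Live rounds.** The live rounds split into consecutive pieces $0,1,\dots,q$, where piece $j$ has $\lambda=2^j\lambda_0$. Each piece $j<q$ is an epoch that ended with $A\ge\Gamma\lambda d\log T$. By (12), its regret against $u$ is at most
$$-3\lambda d\log T+\sum_tY_t.$$
Piece $q$ is either an initial part of an epoch, possibly empty, or the final uniform phase. In the first case its regret is at most $3\lambda d\log T+\sum_tY_t$. In the second case $\lambda\ge T/d$, so its regret is at most $T\log d\le\lambda d\log T$, and we put $Y_t=0$. Since $2^q-\sum_{j<q}2^j=1$,
$$\sum_{t\text{ live}}\big(\ell_t(x_t)-\ell_t(u)\big)\le3\lambda_0\,d\log T+\sum_{t\text{ live}}Y_t.\tag{13}$$

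**Sampling error.** In the deterministic variant $Y_t=0$. For the randomized algorithm, condition on everything drawn before $\omega_t$, including the current sketch. Because the sequence of returns is fixed, this determines whether round $t$ is live. It also determines $\lambda$, $\tau_t$ and $D_t$.

Suppose that round $t$ is live and lies in an epoch. If $\tau_t\ge1/(\lambda T)$, then $\omega_t$ has conditional mean $1$, so $Y_t$ has conditional mean $0$. Otherwise $Y_t=\theta\lambda\tau_t-D_t\le1/T$. These variables are bounded, since Lemma A.1 gives $x_j\ge2^{-T}/d$. Therefore
$$\mathbb E\sum_{t\text{ live}}Y_t\le1.$$

**Remaining terms.** By Lemma E.1, each window is bad with conditional probability at most $T^{-3}$. So a bad window occurs with probability at most $T^{-2}$. By Lemma D.1, the rounds that are not live then add at most $T\log(dT)$ to the regret. Their expected contribution is at most $1$.

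Lemma D.1 also shows that smoothing the played points costs at most $2$, and that replacing $u^*$ by $u$ costs at most $2$. Adding these amounts to (13) proves the theorem. ∎

## D Smoothing and Termination Condition

For $x\in\Delta$, let $x^+=(1-1/T)x+\mathbf 1/(dT)$. We add two safeguards to Algorithm Main.

1. It outputs $x_t^+$ in place of $x_t$. Its internal state is not affected.
2. It switches to $x_t=\mathbf 1/d$ for all remaining rounds if it is about to perform an undefined operation, choose a point outside $\Delta$, or exceed the time or space bound of Lemma C.4.

By Lemmas C.2 and C.4, the second safeguard does not act before the first bad window.

**Lemma D.1.** *For all $x,u\in\Delta$ and all $t$,*
$$\ell_t(x^+)\le\ell_t(x)+2/T,\qquad\ell_t(x^+)\le\ell_t(u)+\log(dT).$$

*Proof.* In every coordinate, $x^+\ge(1-1/T)x$ and $x^+\ge u/(dT)$. Now use $a_t\ge0$ and $-\log(1-1/T)\le2/T$. ∎

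## E Basic Properties of the Gaussian Sketch

We use the following tail bounds [LM00, Lemma 1]. If $S$ is chi-squared with $b$ degrees of freedom, then for every $s>0$,
$$\Pr[S\ge b+2\sqrt{bs}+2s]\le e^{-s},\qquad\Pr[S\le b-2\sqrt{bs}]\le e^{-s}.$$

**Lemma E.1.** *Fix $M\succeq0$ and at most $3T$ vectors. Let $Z$ have $b=\lceil112\log T\rceil$ independent $\mathcal N(0,M/b)$ columns. With probability at least $1-T^{-3}$, each of the vectors $g$ satisfies*
$$\tfrac12\|g\|_M^2\le\|Z^\top g\|_2^2\le2\|g\|_M^2.$$

*Proof.* The variable $\|Z^\top g\|_2^2$ is distributed as $\|g\|_M^2\,S/b$. With $s=b/16$, the tail bounds show that one vector fails with probability at most $2T^{-7}$. A union bound gives failure probability at most $6T^{-6}\le T^{-3}$. ∎
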